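\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ped}{\operatorname{Ped}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}

\title{Asymptotic Unitary Equivalence in $\Z$-stable $C^*$-algebras
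with Arbitrary Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a separable nuclear $C^*$-algebra whose ideals satisfy the UCT,
for instance an AH-algebra, and let $B$ be a separable exact $\Z$-stable
$C^*$-algebra. Consider homomorphisms $\phi,\psi:C\to B$, where either $B$ is
stable or both maps are unital. We prove that $\phi$ and $\psi$ are
asymptotically unitarily equivalent if and only if
\begin{align*}
\tau\circ\phi&=\tau\circ\psi\quad\text{for all lower semicontinuous traces }
\tau\text{ on }B,\\
[\phi]&=[\psi]\quad\text{in }KK(X;C,B),\qquad\text{and}\qquad
\overline R_{\phi,\psi}=0.
\end{align*}
Here $X$ is the primitive ideal space of $C$, and $\overline R_{\phi,\psi}$
is a rotation class, made of determinants on the subquotients where the traces
are finite. Neither algebra is assumed simple, and the maps need not be full
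or injective.

The proof uses a minimax argument to reduce the problem to one factor
representation at a time.
\end{abstract}

\section{Introduction}

Two projections in $M_n$ are conjugate exactly when their traces are equal.
On $\ell^2$ both traces may be infinite, and a second invariant appears.
It was found by Brown, Douglas and Fillmore \cite{BDF}.

\begin{NN}\label{T0}
{\it Let $p$ and $q$ be projections on $\ell^2$ with $p-q$ compact. There is a
unitary $u\in 1+\K$ with $upu^*=q$ if and only if the Fredholm operator
$qp:p\ell^2\to q\ell^2$ has index zero.}
\end{NN}

The algebra $\K+\C p$ is not simple. The obstruction in \ref{T0} is measured
by the trace of its ideal, although this trace may be infinite on $p$ and $q$.
We shall see that obstructions of this kind, together with traces and
$KK$-theory, decide when two homomorphisms into a $\Z$-stable algebra are
equivalent. Here $\Z$ is the Jiang--Su algebra.

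\begin{df}
Homomorphisms $\phi,\psi:C\to B$ are \emph{asymptotically unitarily
equivalent} if there is a norm-continuous path of unitaries $(u_t)_{t\ge0}$ in
the multiplier algebra $M(B)$ with
\[
\lim_{t\to\infty}\|u_t\phi(c)u_t^*-\psi(c)\|=0\quad\text{for all }c\in C.
\]
They are \emph{approximately unitarily equivalent} if this holds for a
sequence of unitaries.
\end{df}

For simple codomains the problem has a long history. Our starting point is the
following result.

\begin{thm}[Lin \cite{L1}]\label{T1}
Two unital monomorphisms from a unital AH-algebra with property (J) to a unital
simple $C^*$-algebra of tracial rank at most one are approximately unitarily
equivalent if and only if they agree in $KL$, on tracial states, and on unitary
groups modulo the closures of the commutator subgroups.
\end{thm}

Theorems of this form now cover all unital embeddings of separable nuclear UCT
algebras into unital simple separable nuclear $\Z$-stable algebras
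\cite{CGSTW}; see also \cite{GLN2,Sch1,Sch2,HW}. Theorem \ref{T1} was proved as
a step towards the finer, asymptotic relation. For simple codomains that
relation is governed by $KK$-theory, traces and the rotation map of Kishimoto
and Kumjian \cite{KK}; see \cite{L2,GLN1}. In all of these results, each
non-zero element of the domain has full image.

Without fullness, there is a complete theory when traces are absent.

\begin{thm}[Kirchberg; see {\cite[Theorem F]{Ga2}}]\label{T2}
Let $C$ be separable and nuclear with primitive ideal space $X$, and let $B$ be
separable, stable and $\mathcal O_\infty$-stable. Suppose that $\phi(c)$ and
$\psi(c)$ generate the same ideal of $B$ for every $c\in C$. Then $\phi$ and
$\psi$ are asymptotically unitarily equivalent if and only if $[\phi]=[\psi]$
in the ideal-related group $KK(X;C,B)$.
\end{thm}

When traces and ideals occur together, the uniqueness theorems known to us
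need strong extra hypotheses. Robert \cite{Ro} treats inductive limits of
one-dimensional noncommutative CW complexes with trivial $K_1$, mapping into
algebras of stable rank one. The recent preprint \cite{OA} classifies separable
nuclear algebras with arbitrary ideals after tensoring with $\K$ and the
Razak--Jacelon algebra $\mathcal W$, which removes all $K$-theory. Our main
result allows traces, ideals and $K$-theory at the same time.

\begin{thm}\label{Tmain}
Let $C$ be a separable nuclear $C^*$-algebra whose ideals satisfy the UCT, and
let $X$ be its primitive ideal space. Let $B$ be a separable exact $\Z$-stable
$C^*$-algebra, and let $\phi,\psi:C\to B$ be homomorphisms. Assume that $B$ is
stable, or that $C$, $B$, $\phi$ and $\psi$ are unital. Then $\phi$ and $\psi$
are asymptotically unitarily equivalent if and only if
\begin{align}
\tau\circ\phi&=\tau\circ\psi\quad\text{for all }\tau\in T(B),\label{c1}\\
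[\phi]&=[\psi]\quad\text{in }KK(X;C,B),\quad\text{and}\label{c2}\\
\overline R_{\phi,\psi}&=0.\label{c3}
\end{align}
\end{thm}

(See \ref{Dtr} for $T(B)$, \ref{DKK} for $KK(X;C,B)$, and \ref{Drot} and
\ref{Dbar} for $\overline R_{\phi,\psi}$.)

Each trace $\tau$ singles out a subquotient $C_\tau$ of $C$ on which
$\tau\circ\phi$ is faithful and densely finite. A $KK(X)$-homotopy from $\phi$
to $\psi$ assigns a real determinant to each element of $K_1(C_\tau)$.
Condition \eqref{c3} asks for one homotopy whose determinants all vanish. The
subquotients are needed even when $C=C_0((0,1])$, which has no $K$-theory
(Example \ref{Ex}).

The proof starts from the stable uniqueness theorem. It gives unitaries which
almost intertwine $\phi\oplus\phi^{\oplus N}$ and $\psi\oplus\phi^{\oplus N}$,
but $N$ grows with the precision. We attach to such a unitary a positive element
of $B$, its \emph{mass}, which measures how much of $\phi^{\oplus N}$ is really
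used. If the mass has small norm, then $N$ can be reduced to $1$, and a bounded
number of copies of $\phi$ can be cancelled. Within one homotopy class, the
masses form a convex set up to closure. By the minimax theorem it is then enough
to make the mass small at a single state, and this state can be taken factorial.
For a factorial state the only obstruction is a rotation number.

Several ingredients are borrowed. The use of random matrices to compare
elements of exact algebras is due to Haagerup and Thorbj{\o}rnsen \cite{HT1}.
Solving a problem in a tracial ultrapower and lifting the solution by $KK$-theory
is Schafhauser's method \cite{Sch1}. Convex separation is combined with
ideal-related stable uniqueness in \cite{OA}, in a different way; we use no
result of that preprint. To our knowledge, the mass and the reduction to
factorial states are new.

Section 2 fixes notation. Section 3 recalls stable uniqueness, defines the
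rotation class, and shows that the three conditions are necessary. Section 4
studies the mass. Section 5 treats a single factor representation. The main
theorem is proved in Section 6, and Section 7 contains special cases and an
example.

\section{Notation and definitions}

\begin{NN}
Ideals are closed and two-sided, and tensor products are minimal. We write $\K$
for the compact operators, $\Ped(D)$ for the Pedersen ideal of $D$, and
$SD=C_0((0,1),D)$. The coordinates of the Hilbert module $H_D=\ell^2(D)$ are
numbered $0,1,2,\dots$. Its compact operators form $D\otimes\K$, and $M_N(D)$
acts on the coordinates $0,\dots,N-1$. For a homomorphism $\theta:C\to M(D)$,
put $\theta^\infty=\diag(\theta,\theta,\dots)$. Matrix amplifications of maps
and traces are not shown in the notation.

Throughout, $C$ is separable and nuclear, $X$ is its primitive ideal space, and
$C_U$ is the ideal belonging to an open set $U\subset X$. The algebra $B$ is
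separable, exact and $\Z$-stable.
\end{NN}

\begin{NN}\label{Dconv}
Write $\phi\sim\psi$ if there is a norm-continuous path of contractions
$v_t\in M(B)$ with $v_t^*\psi(c)v_t\to\phi(c)$ and $v_t\phi(c)v_t^*\to\psi(c)$
for all $c$. This is asymptotic Murray--von Neumann equivalence. It coincides
with asymptotic unitary equivalence if $B$ is stable, and also in the unital
case \cite[Section 3]{Ga1}.

The relation $\sim$ is unchanged if we replace $B$ by $B\otimes\K$ and the maps
by $\phi\otimes e_{00}$ and $\psi\otimes e_{00}$. \emph{We make this replacement
once and for all.} Thus $B$ is stable, and there is an isometry
$\mathsf s\in M(B)$ with $\phi(C)\mathsf s=\psi(C)\mathsf s=0$.

By \cite{DW} there is an isomorphism $\lambda:B\otimes\Z\to B$ such that
$b\mapsto\lambda(b\otimes1)$ is asymptotically unitarily equivalent to the
identity. In particular there are isomorphisms
\begin{equation}\label{lam}
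\lambda_n:B\otimes\Z\to B\quad\text{with}\quad\lambda_n(b\otimes1)\to b
\quad\text{for all }b\in B.
\end{equation}
\end{NN}

\begin{NN}\label{Dtr}
Let $T(B)$ be the set of all lower semicontinuous traces
$\tau:B_+\to[0,\infty]$. They need not be densely finite. For each ideal $J$,
the map which is $0$ on $J_+$ and $\infty$ elsewhere belongs to $T(B)$. So
\eqref{c1} implies that $\phi(c)$ and $\psi(c)$ generate the same ideal for
every $c$.

Let $\Fin\tau$ and $\Ker\tau$ be the ideals generated by the positive elements
of finite trace and of zero trace, respectively. Assuming \eqref{c1}, put
\[
B_\tau=\Fin\tau/\Ker\tau,\qquad
C_\tau=\phi^{-1}(\Fin\tau)/\phi^{-1}(\Ker\tau).
\]
Then $\tau$ is faithful and densely finite on $B_\tau$, and $\phi$ and $\psi$
induce monomorphisms $C_\tau\to B_\tau$.
\end{NN}

\begin{NN}\label{Ddet}
Let $\tau$ be a densely finite lower semicontinuous trace on $D$, and let
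$\mathcal L=\{x\in D\otimes\K:\tau(|x|)<\infty\}$. Let $Y$ be a norm-continuous
path of invertible elements of $1+D\otimes\K$ with end points in
$1+\mathcal L$. With the end points fixed, it is homotopic to a piecewise linear
path in $1+\mathcal L$. For such a path the de la Harpe--Skandalis determinant
\cite{HS} is
\[
\Delta_\tau(Y)=\frac1{2\pi i}\int_0^1\tau(Y_s'Y_s^{-1})\,ds .
\]
It depends only on the homotopy class of $Y$ with fixed end points. It is
additive under concatenation and under pointwise products. On loops it is the
map $K_1(SD)\cong K_0(D)\to\R$ induced by $\tau$. By the trace identity,
\begin{equation}\label{conj}
\Delta_\tau(s\mapsto W_sY_sW_s^*)=\Delta_\tau(Y)
\end{equation}
for every norm-continuous path $W$ of unitary multipliers.
\end{NN}

\begin{NN}\label{DKK}
Let $D$ be separable and let $\theta:C\to M(D)$ be a homomorphism. Let $D_U$ be
the ideal generated by $\theta(C_U)D$. A representation $\sigma$ of $C$ on $H_D$
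is \emph{equivariant} if $\sigma(C_U)H_D\subset H_DD_U$ for all open
$U\subset X$. A \emph{Cuntz pair} is a pair $(\sigma_0,\sigma_1)$ of equivariant
representations such that $\sigma_0(c)-\sigma_1(c)$ is compact for all $c$. The
homotopy classes of Cuntz pairs form Kirchberg's group $KK(X;C,D)$
\cite[Section 12]{Ga2}. If $\theta(c)D$ generates $D$ for every $c\ne0$, this is
the usual group $KK(C,D)$.

For $D=B$, $SB$ or $C_0((0,1],B)$ we always take $\theta=\phi$, regarded as a
constant function in the last two cases. Under \eqref{c1}, both $\phi$ and
$\psi$ define elements of $KK(X;C,B)$.
\end{NN}

\begin{df}\label{Drot}
Assume \eqref{c1}. A \emph{stable homotopy} from $\phi$ to $\psi$ is a family
$\Phi=(\Phi_s)_{s\in[0,1]}$ of equivariant representations on $B\oplus H_B$ such
that
\[
\Phi_0=\phi\oplus\sigma,\qquad\Phi_1=\psi\oplus\sigma
\]
for some $\sigma$, and such that $s\mapsto\Phi_s(c)-\Phi_0(c)$ is a
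norm-continuous path of compact operators for each $c$.

Let $\tau\in T(B)$. By equivariance, each $\Phi_s$ induces a representation of
$C_\tau$ over $B_\tau$, and the differences remain compact. For an invertible
$v\in1+M_n(\Ped(C_\tau))$ define the \emph{rotation number}
\[
R_\tau(\Phi)(v)=\Delta_\tau\big(s\mapsto\Phi_s(v)\Phi_0(v)^{-1}\big).
\]
The end point $\psi(v)\phi(v)^{-1}\oplus1$ lies in $1+\mathcal L$, so this makes
sense. When $v$ moves along a piecewise linear path $v_r$, the value changes by
$\Delta_\tau(\psi(v_r))-\Delta_\tau(\phi(v_r))$, which is zero by \eqref{c1}.
Every $K_1$-class has a unitary representative of the above form. Hence we get a
homomorphism $R_\tau(\Phi):K_1(C_\tau)\to\R$, and an element
\[
R(\Phi)=(R_\tau(\Phi))_\tau\in\mathcal H:=
\prod_{\tau\in T(B)}{\rm Hom}(K_1(C_\tau),\R).
\]
It is additive under direct sums and concatenation, and it changes sign when
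$\Phi$ is reversed.

In the same way, an element of $KK(X;C,SB)$ induces maps
$K_1(C_\tau)\to K_0(B_\tau)\to\R$. Let $\mathcal R\subset\mathcal H$ be the image
of $KK(X;C,SB)$.
\end{df}

\section{Stable uniqueness and the rotation class}

We shall use the following known results. Part (1) is a case of
\cite[Theorem 4.2]{KR}. Parts (2) and (3) are the ideal-related forms of the
absorption and stable uniqueness theorems of \cite{DE}. See
\cite[Sections 11--13]{Ga2} and \cite{GS}, and see \cite[Theorem C]{Sz} for (3)
in the form given here.

\begin{thm}\label{SU}
Let $\theta:C\to M(D)$ be a homomorphism.
\begin{enumerate}
\item[(1)] Let $\rho:C\to D$ be completely positive, with
$\rho(c)\in\overline{D\theta(c)D}$ for all $c\in C_+$. Then $\rho$ is a
point-norm limit of maps $c\mapsto\sum_{i=1}^rd_i^*\theta(c)d_i$ with $d_i\in D$.
\end{enumerate}
Suppose further that $D$ is separable and that $\theta(C)\mathsf s=0$ for some
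isometry $\mathsf s\in M(D)$.
\begin{enumerate}
\item[(2)] For every equivariant $\sigma$ there is a norm-continuous path of
unitaries $V_t:H_D\oplus H_D\to H_D$ such that, for all $c$, the operator
$V_t(\sigma\oplus\theta^\infty)(c)V_t^*-\theta^\infty(c)$ is compact for all $t$
and tends to $0$.
\item[(3)] If a Cuntz pair $(\sigma_0,\sigma_1)$ has class zero in $KK(X;C,D)$,
there is a norm-continuous path of unitaries $u_t$, with $u_t-1$ compact and
$u_0=1$, such that
$u_t(\sigma_0\oplus\theta^\infty)(c)u_t^*\to(\sigma_1\oplus\theta^\infty)(c)$
for all $c$.
\end{enumerate}
\end{thm}

\begin{lem}\label{coset}
Assume \eqref{c1}. A stable homotopy from $\phi$ to $\psi$ exists if and only if
\eqref{c2} holds. In that case the elements $R(\Phi)$ form a single coset of
$\mathcal R$.
\end{lem}

\begin{proof}
If $\Phi$ is a stable homotopy, then $(\Phi_s,\Phi_0)$ is a homotopy of Cuntz
pairs, which gives \eqref{c2}. Conversely, take $u_t$ from \ref{SU}(3) and put
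$\Phi_s=\Ad u_{s/(1-s)}\circ(\phi\oplus\phi^\infty)$ for $s<1$, and
$\Phi_1=\psi\oplus\phi^\infty$.

Let $\Phi$ and $\Phi'$ be two stable homotopies. After adding constant summands,
they have the same end points. Then $\Phi$ followed by the reverse of $\Phi'$ is
a loop. With the constant loop it forms a Cuntz pair over $SB$, so
$R(\Phi)-R(\Phi')\in\mathcal R$.

Now let $(\sigma_0,\sigma_1)$ be a Cuntz pair over $SB$. Add $\phi^\infty$ to
both terms and conjugate by the unitary $V_0$ which \ref{SU}(2) provides for
$\sigma_1$. Both terms become compact perturbations of the constant
representation $\phi^\infty$, that is, loops based at $\phi^\infty$. Adding the
first loop and the reverse of the second to $\Phi$, as direct summands, changes
$R(\Phi)$ by the image of $[\sigma_0,\sigma_1]$.
\end{proof}

\begin{df}\label{Dbar}
Assume \eqref{c1} and \eqref{c2}. The \emph{rotation class}
$\overline R_{\phi,\psi}\in\mathcal H/\mathcal R$ is the coset in \ref{coset}.
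Thus $\overline R_{\phi,\psi}=0$ if and only if some stable homotopy has
$R(\Phi)=0$.
\end{df}

\begin{prop}\label{nec}
If $\phi\sim\psi$, then \eqref{c1}, \eqref{c2} and \eqref{c3} hold.
\end{prop}

\begin{proof}
Let $u_t\in M(B)$ be unitaries with $\Ad u_t\circ\phi\to\psi$. The unitary group
of $M(B)$ is connected, so we may take $u_0=1$. Lower semicontinuity gives
$\tau\circ\psi\le\tau\circ\phi$, and symmetry gives \eqref{c1}. Put
$\Phi_s=\Ad u_{s/(1-s)}\circ\phi$ and $\Phi_1=\psi$. This is a stable homotopy
with $\sigma=0$.

Fix $\tau$ and $v$ as in \ref{Drot}. By \eqref{conj}, the part of the path up to
time $t$ has determinant zero. For large $t$ the remaining part is short, so
\[
R_\tau(\Phi)(v)=\frac1{2\pi i}\,
\tau\big(\log(\psi(v)\,u_t\phi(v)^{-1}u_t^*)\big).
\]
The logarithm tends to $0$ in norm. The trace of its support is at most the sum
of the traces of the supports of $\phi(v)-1$ and $\psi(v)-1$, and these are
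finite. Hence $R_\tau(\Phi)(v)=0$.
\end{proof}

From now on we write
\[
\alpha=\diag(\phi,\phi,\phi,\dots),\qquad\beta=\diag(\psi,\phi,\phi,\dots)
\]
for the indicated representations on $H_B$. They differ only in coordinate $0$.

\begin{lem}\label{normal}
Assume \eqref{c1}, \eqref{c2} and \eqref{c3}. There is a stable homotopy $\Phi$
with $\Phi_0=\alpha$, $\Phi_1=\beta$ and $R(\Phi)=0$, and there are unitaries
$U_t(s)\in1+B\otimes\K$, continuous in $(t,s)$, such that $U_t(0)=1$ and
\begin{equation}\label{Ut}
\lim_{t\to\infty}\ \sup_{s\in[0,1]}
\|U_t(s)\alpha(c)U_t(s)^*-\Phi_s(c)\|=0\quad\text{for all }c\in C.
\end{equation}
\end{lem}

\begin{proof}
Start with a stable homotopy $\Phi'$ from $\phi\oplus\sigma$ to
$\psi\oplus\sigma$ with $R(\Phi')=0$. Take $V_t$ from \ref{SU}(2). Put
$\sigma_r=\Ad V_{r/(1-r)}\circ(\sigma\oplus\phi^\infty)$ for $r<1$, and
$\sigma_1=\phi^\infty$. Let $\Phi$ be the concatenation of the three paths
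\[
r\mapsto\phi\oplus\sigma_{1-r},\qquad
s\mapsto\Ad(1\oplus V_0)\circ(\Phi'_s\oplus\phi^\infty),\qquad
r\mapsto\psi\oplus\sigma_r .
\]
It runs from $\alpha$ to $\beta$. Fix $\tau$ and $v$. Let $Y_s$ be the path
$\Phi'_s(v)\Phi'_0(v)^{-1}\oplus1$, conjugated by $1\oplus V_0$, and let
$a_r=1\oplus\sigma_r(v)\sigma_1(v)^{-1}$. The path defining $R_\tau(\Phi)(v)$
runs along three sides of the square $(s,r)\mapsto Y_sa_r$, and the fourth side
is $Y$. So $R(\Phi)=0$.

The Cuntz pair $(\alpha,\Phi)$ over $C_0((0,1],B)$ has class zero, because the
cone is equivariantly contractible. Apply \ref{SU}(3) to it. Then replace $\Phi$
by $\Phi\oplus\phi^\infty$ and renumber the coordinates other than $0$.
\end{proof}

\section{Almost intertwining matrices}

In this section $\mathcal F$ is a finite self-adjoint subset of the unit ball of
$C$, and $0<\ep\le1$. We write $O(\dt)$ for a quantity whose norm is at most an
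absolute constant times $\dt$.

\begin{df}
For $u\in1+B\otimes\K$, let $\dfc_{\mathcal F}(u)$ be the largest of the numbers
\[
\|u^*u-1\|,\qquad\|uu^*-1\|,\qquad\|u\alpha(c)-\beta(c)u\|\quad(c\in\mathcal F).
\]
We say that $u$ has \emph{size} $N$ if $u-1\in M_N(B)$. An
\emph{$(\mathcal F,\ep)$-class} is the set of elements of finite size in one path
component of the open set $\{u:\dfc_{\mathcal F}(u)<\ep\}$. By truncation, two
elements of a class are joined within it by a path of bounded size.

For $u=1+y$ of finite size and $K\ge1$, the \emph{mass} of $u$ beyond the first
$K$ coordinates is
\[
m_K(u)=\sum_{i\ge K}(yy^*+y^*y)_{ii}\in B_+ .
\]
It does not depend on the upper left $K\times K$ block of $u$. In particular, it
vanishes if $u$ has size $K$.
\end{df}

We use the same notation over $B\otimes\Z$, with the maps $\phi\otimes1$ and
$\psi\otimes1$. The isomorphisms $\lambda_n$ of \eqref{lam} bring us back to
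$B$. On a compact family of elements of bounded size, they change the defect by
an amount which tends to $0$ uniformly.

A column $x=(x_j)$ with finitely many entries in $M(B)$ is called
\emph{$(\mathcal F,\dt)$-admissible} if
\[
\|x^*x-1\|\le\dt\quad\text{and}\quad\|x\phi(c)-\phi(c)x\|\le\dt
\quad\text{for }c\in\mathcal F,
\]
where $\phi(c)x$ is the column $(\phi(c)x_j)$.

\begin{lem}\label{spread}
Let $u$ have size $N\ge K$, with $\dfc_{\mathcal F}(u)\le1$. Let $x$ be
$(\mathcal F,\dt)$-admissible, where $0\le\dt\le1$. Then $u$ is joined, by a path
of bounded size and defect at most $\dfc_{\mathcal F}(u)+O(\dt)$, to an element
$u'$ with
\[
m_K(u')\le(1+\dt)\sum_jx_j\,m_K(u)\,x_j^* .
\]
Equality holds if $\dt=0$. The element $u'$ depends continuously on $u$, and
$u'=u$ if $u$ has size $K$.
\end{lem}

\begin{proof}
Write $u=1+y$. For $\vartheta\in[0,\pi/2]$ define a matrix $V=V_\vartheta$ as
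follows. It is the identity on the coordinates $i<K$. Each coordinate
$K\le i<N$ is sent by $\cos\vartheta$ to itself, and by $(\sin\vartheta)x$ to its
own block of new coordinates. Then $\|V^*V-1\|\le\dt$, and $V$ commutes with
$\alpha$ and with $\beta$ up to $\dt$ on $\mathcal F$. Moreover
$V(\alpha-\beta)V^*=\alpha-\beta$. For $u_\vartheta=1+VyV^*$ this gives
\begin{align*}
u_\vartheta^*u_\vartheta-1&=V\big(u^*u-1+y^*(V^*V-1)y\big)V^*,\\
u_\vartheta\alpha(c)-\beta(c)u_\vartheta
&=V\big(u\alpha(c)-\beta(c)u\big)V^*+O(\dt),
\end{align*}
and a similar formula for $u_\vartheta u_\vartheta^*-1$. So the defect is as
claimed. Put $u'=u_{\pi/2}=1+y'$. Then $y'y'^*\le(1+\dt)Vyy^*V^*$ and
$y'^*y'\le(1+\dt)Vy^*yV^*$, with equality if $\dt=0$. Now sum the diagonal
entries with index at least $K$.
\end{proof}

The next lemma is the first of the places where $\Z$-stability is essential.

\begin{lem}\label{convex}
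Let $u_0$ and $u_1$ lie in an $(\mathcal F,\ep)$-class $\U$, and let $\eta>0$.
There is a path $(u_t')_{t\in[0,1]}$ of bounded size in $\U$ with
\[
\|m_K(u_t')-(1-t)m_K(u_0)-t\,m_K(u_1)\|<\eta\quad\text{for all }t.
\]
If $u_0$ and $u_1$ have size $K$, we may take $u_0'=u_0$ and $u_1'=u_1$.
\end{lem}

\begin{proof}
Join $u_0$ to $u_1$ by a path $u_s$ of bounded size in $\U$. Choose a positive
contraction $z\in\Z$ whose distribution under the trace $\tau_\Z$ is Lebesgue
measure on $[0,1]$ (see \cite{Ror}). For a small $\dt>0$ put
\[
g_t(r)=\min\{1,\max\{0,((1+\dt)t-r)/\dt\}\}\qquad(t,r\in[0,1]).
\]
The function $r\mapsto u_{g_t(r)}$, evaluated at $z$, is a matrix $\tilde u_t$
over $B\otimes\Z$. These matrices form a path from $u_0\otimes1$ to
$u_1\otimes1$ of defect less than $\ep$. Also
\[
({\rm id}\otimes\tau_\Z)(m_K(\tilde u_t))=\int_0^1m_K(u_{g_t(r)})\,dr .
\]
As $\dt\to0$, this converges to $(1-t)m_K(u_0)+t\,m_K(u_1)$, uniformly in $t$.

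The algebra $\Z$ has the Dixmier property \cite{HZ}. So there are unitaries
$w_j\in\Z$ and weights $p_j$ with sum $1$ such that
$\sum_jp_j(1\otimes w_j)a(1\otimes w_j)^*$ is as close as we like to
$({\rm id}\otimes\tau_\Z)(a)\otimes1$, for all $a$ in the compact set
$\{m_K(\tilde u_t)\}$. The column $(p_j^{1/2}\otimes w_j)$ is
$(\mathcal F,0)$-admissible. Apply \ref{spread} to each $\tilde u_t$ with this
column, and then apply $\lambda_n$ for large $n$. The resulting path $u'_t$ lies
in $\U$ and has the required masses.

If $u_0$ and $u_1$ have size $K$, then $u_i'=\lambda_n(u_i\otimes1)$ for $i=0,1$.
Adding $(1-t)(u_0-u_0')+t(u_1-u_1')$ corrects the end points. This term is small,
and it does not affect $m_K$.
\end{proof}

\begin{NN}\label{semi}
Let $\ell_1,\dots,\ell_r$ be the creation operators on the full Fock space, so
that $\ell_i^*\ell_j=\dt_{ij}1$. The operators $\xi_i=\ell_i+\ell_i^*$ form a
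free semicircular system $\xi$. There are bounded self-adjoint $r$-tuples
$\xi^{(k)}$ in $\Z$ such that
\begin{equation}\label{strong}
\limsup_{k\to\infty}\|P(\xi^{(k)})\|\le\|P(\xi)\|
\end{equation}
for every noncommutative polynomial $P$ whose coefficients are matrices over the
unitization $\tilde B$.

This is known (compare \cite{Oz}), and we recall the reason. By \cite{HT2} there
are tuples $g^{(k)}$ in $M_k$ which converge strongly to $\xi$. By \cite{Ma},
almost surely an independent Gaussian tuple $G^{(k)}$ in $M_k\otimes M_{k+1}$ is
strongly asymptotically free from $g^{(k)}\otimes1$, and also from
$1\otimes g^{(k+1)}$. A rotation of two free semicircular systems is again a
semicircular system. So rotating $g^{(k)}\otimes1$ to $G^{(k)}$, and then
$G^{(k)}$ to $1\otimes g^{(k+1)}$, gives strongly convergent tuples in the
dimension drop algebras $Z_{k,k+1}\subset\Z$. They define an embedding of
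$C^*(\xi)$ in $\prod\Z/\bigoplus\Z$. Tensoring with the exact algebra
$M_n(\tilde B)$ gives \eqref{strong}.
\end{NN}

\begin{lem}\label{compress}
Let $(u_s)_{s\in[0,1]}$ be a path of bounded size, possibly constant, with
$\dfc_{\mathcal F}(u_s)<\ep$ and $\|m_K(u_s)\|\le\kappa\le1$. There is a path
$(v_s)$ of size $K+1$ such that each $v_s$ is joined to $u_s$ through elements of
defect less than $\ep+O(\sqrt\kappa)$. If $u_0$ and $u_1$ have size $K$, we may
take $v_0=u_0$ and $v_1=u_1$.
\end{lem}

\begin{proof}
Write $u_s=1+y$, of size $N\ge K$, and index the creation operators by
$K\le i<N$. Define matrices $V_\vartheta$ and $L$ over the algebra which they
generate. The matrix $V_\vartheta$ is the identity on the coordinates $i<K$. It
sends each coordinate $K\le i<N$ by $\cos\vartheta$ to itself, and by
$(\sin\vartheta)\ell_i$ to the single new coordinate $N$. The matrix $L$ sends
each coordinate $K\le i<N$ by $\ell_i^*$ to coordinate $N$, and it is zero on the
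other coordinates.

The isometry $V_\vartheta$ commutes exactly with $\alpha$ and $\beta$. As in
\ref{spread}, the element $1+V_\vartheta yV_\vartheta^*$ has defect less than
$\ep$. For any $a\in M_N(B)$, the only non-zero entry of $LaL^*$ is
$\sum_{i\ge K}a_{ii}\otimes1$. Taking $a=yy^*$ and $a=y^*y$ gives
\[
\|Ly\|\le\sqrt\kappa,\qquad\|yL^*\|\le\sqrt\kappa .
\]
The matrix $S_\vartheta=V_\vartheta+(\sin\vartheta)L$ involves only the
operators $\xi_i$. Put
\begin{align*}
v(s,\vartheta)&=1+S_\vartheta yS_\vartheta^*-(\sin^2\vartheta)LyL^*\\
&=1+V_\vartheta yV_\vartheta^*
+(\sin\vartheta)(LyV_\vartheta^*+V_\vartheta yL^*).
\end{align*}
By the second line, its defect is less than $\ep+O(\sqrt\kappa)$. By the first
line, it is a polynomial in $\xi$ of degree at most two, whose coefficients are
matrices over $\tilde B$ depending continuously on $(s,\vartheta)$.

Substitute $\xi^{(k)}$ for $\xi$, with $k$ large, and then apply $\lambda_n$,
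with $n$ large. By \eqref{strong} and compactness, the bound on the defect
persists. At $\vartheta=0$ we get an element arbitrarily close to $u_s$. At
$\vartheta=\pi/2$ only the coordinates $0,\dots,K-1$ and $N$ are used. A path of
scalar unitaries, acting on the coordinates $i\ge K$, moves coordinate $N$ to
coordinate $K$ without changing the defect. This gives $v_s$. The end points are
corrected as in \ref{convex}.
\end{proof}

A state $f$ of $B$ is \emph{factorial} if $\pi_f(B)''$ is a factor, where $\pi_f$
is the GNS representation.

\begin{thm}\label{minimax}
For every $(\mathcal F,\ep)$-class $\U$,
\[
\inf_{u\in\U}\|m_1(u)\|=\sup_{f\ {\rm factorial}}\ \inf_{u\in\U}f(m_1(u)).
\]
\end{thm}

\begin{proof}
Let $\kappa$ be the left side. It clearly dominates the right side, so we may
assume $\kappa>0$. Let $Q$ be the weak$^*$ compact convex set of positive
functionals on $B$ of norm at most one. Put
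\[
\mu(f)=\inf_{u\in\U}f(m_1(u))\qquad(f\in Q).
\]
This function is concave, upper semicontinuous and positively homogeneous. By
\ref{convex}, the closure of $\{m_1(u):u\in\U\}$ is convex. So the minimax
theorem gives $\max_Q\mu=\kappa$. The set where the maximum is attained is
compact and convex, and by homogeneity it consists of states. Let $f$ be one of
its extreme points. We show that $f$ is factorial.

Suppose that $z\ne0,1$ is a central projection of $\pi_f(B)''$, which we view as
a direct summand of $B^{**}$. Then $0<p<1$, where $p=f(z)$. We have
$f=(1-p)f_0+pf_1$, where the distinct states $f_0$ and $f_1$ are the
normalizations of $f((1-z)\,\cdot\,)$ and $f(z\,\cdot\,)$.

By Kaplansky's theorem, $z$ is a strong limit of positive contractions in $B$.
Their commutators with elements of $B$ tend weakly to zero. Passing to convex
combinations, we get a sequence of positive contractions $e_n\in B$ with
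\[
\|[e_n,b]\|\to0\quad(b\in B),\qquad\pi_f(e_n)\to z\ \text{ strongly}.
\]

Let $u_0,u_1\in\U$. Since the defect condition is open, they are joined in $\U$
by a polynomial path $u_s=1+\sum_js^jy_j$. Put
\[
u^{(n)}_t=1+\sum_j(te_n)^jy_j\qquad(t\in[0,1]).
\]
For each $t$, the formula $g\otimes b\mapsto(g(te_n)b)_n$ defines a homomorphism
$C([0,1],B)\to\ell^\infty(B)/c_0(B)$. Hence
$\limsup_n\dfc_{\mathcal F}(u_t^{(n)})\le\max_s\dfc_{\mathcal F}(u_s)<\ep$. By
equicontinuity this holds uniformly in $t$. As $u_0^{(n)}=u_0$, we get
$u_1^{(n)}\in\U$ for large $n$. In the representation $\pi_f$, the elements
$u_1^{(n)}$ converge $*$-strongly to $(1-z)u_0+zu_1$. Therefore
\[
f(m_1(u_1^{(n)}))\to(1-p)f_0(m_1(u_0))+pf_1(m_1(u_1)).
\]
Since $u_0$ and $u_1$ were arbitrary, $\kappa=\mu(f)\le(1-p)\mu(f_0)+p\mu(f_1)$.
So $\mu(f_0)=\mu(f_1)=\kappa$, which contradicts the extremality of $f$.
\end{proof}

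\section{Factor representations}

In this section we assume \eqref{c1}, \eqref{c2} and \eqref{c3}, and that every
$C_\tau$ satisfies the UCT. Fix $\Phi$ and $U_t(s)$ as in \ref{normal}. By
\eqref{Ut}, for all large $t$ the unitaries $U_t(1)$ lie in one path component of
$\{\dfc_{\mathcal F}<\ep\}$. Let $\U(\mathcal F,\ep)$ be the corresponding class.
These classes decrease when $\mathcal F$ grows and $\ep$ decreases.

\begin{NN}\label{fac}
Fix a factorial state $f$ of $B$, and put $\N=\pi_f(B)''$. This factor has
separable predual, and it is properly infinite because $B$ is stable. Let
$\mathcal K(\N)$ be its largest proper ideal. This is the ideal generated by the
finite projections, and it is zero in type III. Put
\[
C_f=(\pi_f\circ\phi)^{-1}(\mathcal K(\N)).
\]
Choose an approximate unit $(k_n)$ of $C_f$ which is quasicentral in $C$ and
satisfies $k_{n+1}k_n=k_n$.

If $\N$ has type I, then $\pi_f(B)\cap\mathcal K(\N)=0$, because a $\Z$-stable
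algebra has no elementary subquotient. So either $\pi_f\phi(C_f)=0$, or $\N$ has
type II$_\infty$. In the latter case let $\Tr$ be its trace, and put
$\tau=\Tr\circ\pi_f\in T(B)$. Then $\Fin\tau=\pi_f^{-1}(\mathcal K(\N))$ and
$\Ker\tau=\ker\pi_f$. Thus $B_\tau\subset\mathcal K(\N)$ and
$C_\tau\cong\pi_f\phi(C_f)$.
\end{NN}

We first show that the part of $\phi$ outside $C_f$ can be copied at no cost in
$f$.

\begin{lem}\label{tail}
Let $\mathcal F$ and $0<\dt\le1$ be given. For all large $n$ the following holds.
For every $\eta>0$ there is an $(\mathcal F,\dt)$-admissible column
$(x_0,\dots,x_r)$ with
\[
x_0=\phi(k_n)^{1/2}\quad\text{and}\quad\sum_{j\ge1}f(x_jx_j^*)<\eta .
\]
\end{lem}

\begin{proof}
Extend $\phi$ to a unital map from the forced unitization $\tilde C$ to
$\tilde B$. Put $\dt'=\dt^2/16$ and
$\mathcal E=\{1\}\cup\mathcal F\cup\{c^*c:c\in\mathcal F\}$. By the Choi--Effros
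theorem there is a unital completely positive map $\rho:\tilde C\to\tilde C$
which vanishes on $C_f$ and satisfies $c-\rho(c)\in C_f$ for all $c$. Put
$\gamma(c)=(1-k_n)^{1/2}c(1-k_n)^{1/2}$. For large $n$ we have
\begin{equation}\label{tail1}
\|k_n^{1/2}ck_n^{1/2}+\gamma(c)-c\|<\dt',\qquad
\|\gamma(c)-\gamma\rho(c)\|<\dt'\qquad(c\in\mathcal E).
\end{equation}
Fix such an $n$, and fix $\eta>0$.

We work in $\N$ and omit $\pi_f$. Choose isometries $v_j\in\N$ with
$\sum_jv_jv_j^*=1$, and put $\chi(c)=\sum_jv_j\,\phi\gamma\rho(c)\,v_j^*$. This
completely positive map vanishes on $C_f$. The algebra $\N/\mathcal K(\N)$ is
simple. The homomorphism $\tilde C\to\N/\mathcal K(\N)$ induced by $\phi$ has
kernel exactly $C_f$, because $(1-\phi(c))\mathsf s=\mathsf s$ for $c\in C$. By
\ref{SU}(1), there are a finite column $y=(y_i)$ over $\N$ and elements
$b_c\in\mathcal K(\N)$ with
\[
\|y^*\phi(c)y-\chi(c)-b_c\|<\dt'\qquad(c\in\mathcal E).
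\]
Consequently
\begin{equation}\label{tail2}
\|(yv_j)^*\phi(c)(yv_j)-\phi\gamma(c)-v_j^*b_cv_j\|<2\dt' .
\end{equation}
As $j\to\infty$, we have $\sum_if(y_iv_jv_j^*y_i^*)\to0$. Also
$v_j^*b_cv_j\to0$ $\sigma$-weakly, since $\Tr(v_j^*pv_j)\to0$ for each finite
projection $p$.

Now let $\mathcal T\subset\tilde B^{\mathcal E}$ be the set of tuples
$(x^*\phi(c)x)_{c\in\mathcal E}$, where $x$ is a finite column over $\tilde B$
with $\sum_if(x_ix_i^*)<\eta$. This set is convex, as one sees by concatenating
weighted columns. Consider the column over $\tilde B^{**}$ which equals $yv_j$ on
the summand $\N$ and $(\phi(1-k_n)^{1/2},0,\dots,0)$ on the complementary
summand. For large $j$, Kaplansky's theorem shows that its tuple lies in the
weak$^*$ closure of $\mathcal T$. By \eqref{tail2}, this closure contains a point
within $2\dt'$ of $(\phi\gamma(c))_c$. By the Hahn--Banach theorem, $\mathcal T$
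itself contains a point within $3\dt'$ of $(\phi\gamma(c))_c$.

Adjoin $x_0=\phi(k_n)^{1/2}$ to the corresponding column. By \eqref{tail1}, the
new column $x$ satisfies $\|x^*\phi(c)x-\phi(c)\|<4\dt'$ for $c\in\mathcal E$.
Expanding the square gives $\|\phi(c)x-x\phi(c)\|^2\le16\dt'=\dt^2$ for
$c\in\mathcal F$.
\end{proof}

\begin{NN}\label{ultra}
Suppose that $\N$ has type II$_\infty$, and fix a free ultrafilter $\omega$. Let
$\mathfrak N$ be the quotient of $\ell^\infty(\N)$ by the ideal of sequences
which tend to $0$ in measure along $\omega$. These are the sequences $(a_j)$ with
$\lim_\omega\Tr(1_{(r,\infty)}(|a_j|))=0$ for every $r>0$. We regard $\N$ as the
constant sequences, and we omit $\pi_f$ when elements of $M(B)$ are viewed in
$\mathfrak N$.

Let $\mathfrak K$ be the ideal of $\mathfrak N$ generated by a non-zero finite
projection $p\in\N$. It contains $\mathcal K(\N)$. Its full corner
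$p\mathfrak Np$ is the II$_1$ factor $(p\N p)^\omega$. Hence $\mathfrak K$ is
simple, $K_1(\mathfrak K)=0$, and the trace of $\mathfrak K$ which extends $\Tr$
identifies $K_0(\mathfrak K)$ with $\R$.

There is a unitary $w\in\mathfrak N$ with
\begin{equation}\label{w}
w\phi(c)w^*=\psi(c)\quad\text{for all }c\in C_f .
\end{equation}
Indeed, by \eqref{c1} the maps $\phi$ and $\psi$ extend to normal
trace-preserving embeddings in $\N$ of the von Neumann algebra generated by
$C_\tau$ in the GNS representation of $\tau\circ\phi$. This algebra is semifinite
and injective. By Connes' theorem \cite{Co}, any finite subset of $\Ped(C_\tau)$
is approximately contained, in the $2$-norm, in a finite-dimensional subalgebra
whose unit has finite trace. The two embeddings of this subalgebra are conjugate
by a unitary of $\N$. A sequence of such unitaries gives $w$. Each of them has a
logarithm of norm at most $\pi$, so $w=e^{ih}$ for a self-adjoint
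$h\in\mathfrak N$.
\end{NN}

The next lemma is the only place where the rotation numbers and the UCT are used.

\begin{lem}\label{kth}
Suppose that $\pi_f\phi(C_f)\ne0$. Let $\mathcal F'$ be a finite self-adjoint
subset of the unit ball of $C_f$, and let $0<\dt\le1$. There are $N\ge1$, a
unitary $u\in\U(\mathcal F\cup\mathcal F',\dt)$ of size $N$, and self-adjoint
elements $h_1,h_2\in M_N(\mathfrak N)$ of norm at most $\pi$, such that
\[
[h_j,\alpha(c)]=O(\dt)\quad(c\in\mathcal F'),\qquad
u\,e^{ih_1}e^{ih_2}=(w\oplus1)+O(\dt).
\]
\end{lem}

\begin{proof}
Each $\Phi_s$ is the sum of the diagonal map $\alpha$ and a map into
$B\otimes\K$. It therefore induces a representation on $H_{\mathfrak N}$. Put
$W_s=e^{ish}\oplus1$ and
\[
\Psi_s(c)=W_s^*\Phi_s(c)W_s\qquad(c\in C_\tau).
\]
By \eqref{w}, $\Psi_0=\Psi_1=\alpha$. By equivariance,
$\Psi_s(c)-\alpha(c)\in\mathfrak K\otimes\K$.

Choose a separable $C^*$-subalgebra $\mathfrak N_0\subset\mathfrak N$ containing
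$h$, $\mathsf s$ and the image of $B$, such that
$\mathfrak K_0=\mathfrak N_0\cap\mathfrak K$ has the following properties: it is
simple, $K_1(\mathfrak K_0)=0$, and the trace maps $K_0(\mathfrak K_0)$
injectively onto a divisible subgroup of $\R$. This is done by the usual
countable closing-off argument. Then $(\Psi,\alpha)$ is a Cuntz pair for $C_\tau$
over $S\mathfrak K_0$. Since $K_0(\mathfrak K_0)$ is divisible, the UCT gives
\[
KK(C_\tau,S\mathfrak K_0)\cong{\rm Hom}(K_1(C_\tau),K_0(\mathfrak K_0)).
\]
The class of $(\Psi,\alpha)$ sends $[v]$ to the determinant of the loop
\[
\Psi_s(v)\alpha(v)^{-1}
=\big(W_s^*\,\Phi_s(v)\alpha(v)^{-1}\,W_s\big)\cdot
\big(W_s^*\alpha(v)W_s\alpha(v)^{-1}\big).
\]
By \eqref{conj}, the first factor has determinant $R_\tau(\Phi)(v)=0$. The second
factor equals $e^{-ish}\phi(v)e^{ish}\phi(v)^{-1}\oplus1$, and it also has
determinant zero by \eqref{conj}. So the class is zero.

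Fix $t$ so large that the supremum in \eqref{Ut} is less than $\dt/4$ on
$\mathcal F\cup\mathcal F'$ at all times from $t$ on. Let $u$ be a unitary of
finite size very close to $U_t(1)$. Apply \ref{SU}(3) with domain $C_\tau$, with
$D=S\mathfrak K_0$ and $\theta=\phi$. Equivariance is automatic here, since
$\mathfrak K_0$ is simple and $\phi$ is injective on $C_\tau$. After adding a
further copy of $\phi^\infty$, we get a loop of unitaries $Y(s)$, with $Y(s)-1$
compact and $Y(0)=Y(1)=1$, such that
\[
\|Y(s)\alpha(c)Y(s)^*-\Psi_s(c)\|<\dt\qquad(c\in\mathcal F').
\]
The unitaries $g(s)=U_t(s)^*W_sY(s)$ commute with $\alpha(\mathcal F')$ up to
$O(\dt)$. They form a path from $1$ to $U_t(1)^*(w\oplus1)$. Approximate this
path by one which uses finitely many coordinates, and number the added
coordinates after the old ones. We obtain unitaries $g_0=1,g_1,\dots,g_r$ in some
$M_{N_0}(\mathfrak N)$, where $u$ has size $N_0$, with
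\[
\|g_i-g_{i-1}\|<\dt,\qquad[g_i,\alpha(c)]=O(\dt)\quad(c\in\mathcal F'),\qquad
ug_r=(w\oplus1)+O(\dt).
\]

Put $N=(r+1)N_0$ and $G=\diag(g_r,g_{r-1},\dots,g_0)$. Let $T$ be the cyclic
permutation of the blocks with $TGT^*=\diag(g_0,g_r,\dots,g_1)$. Then
\[
GTG^*T^*=\diag(g_r,\ g_{r-1}g_r^*,\ \dots,\ g_0g_1^*)=(g_r\oplus1)+O(\dt).
\]
Write $T=e^{ia}$, where $a$ is a self-adjoint scalar matrix with $\|a\|\le\pi$.
Take $h_1=GaG^*$ and $h_2=-a$.
\end{proof}

\begin{thm}\label{local}
For every $(\mathcal F,\ep)$ and every factorial state $f$ of $B$,
\[
\inf\{f(m_1(u)):u\in\U(\mathcal F,\ep)\}=0.
\]
\end{thm}

\begin{proof}
Fix $\dt>0$ so small that every term $O(\dt)$ below is less than $\ep$. Choose
$n$ so large that \ref{tail} holds and $\|[k_{n+2},c]\|<\dt$ for
$c\in\mathcal F$. Put $k=k_{n+2}$, $k'=k_{n+1}$ and $x_0=\phi(k_n)^{1/2}$. Let
$\eta>0$.

\medskip
\noindent{\it Claim.} There is $u'\in\U(\mathcal F,\ep)$ with
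$\dfc_{\mathcal F}(u')=O(\dt)$ and $f(x_0m_1(u')x_0)<\eta$.

\medskip
The claim implies the theorem. Indeed, \ref{tail} gives an
$(\mathcal F,\dt)$-admissible column $(x_0,\dots,x_r)$ with
$\|m_1(u')\|\sum_{j\ge1}f(x_jx_j^*)<\eta$. Then \ref{spread} gives
$u''\in\U(\mathcal F,\ep)$ with $f(m_1(u''))\le4\eta$.

If $\pi_f\phi(C_f)=0$, then $\pi_f(x_0)=0$, and any $u'\in\U(\mathcal F,\dt)$
proves the claim. Otherwise apply \ref{kth} with
$\mathcal F'=\{k,k'\}\cup\mathcal Fk\cup k\mathcal F$. All matrices below have
size $N$.

\medskip
\noindent{\it Step 1: cutting down to the ideal.}
Put $h_j'=\alpha(k)h_j\alpha(k)$. For $c\in\mathcal F$,
\[
\alpha(c)h_j'-h_j'\alpha(c)=h_j\,\alpha(ck^2-k^2c)+O(\dt)=O(\dt).
\]
Put $z=\alpha(k')$. Since $kk'=k'$, both $h_j'z-zh_j$ and $zh_j'-h_jz$ are
$O(\dt)$. The same then holds for the exponentials. With
$g=e^{ih_1}e^{ih_2}$ and $g'=e^{ih_1'}e^{ih_2'}$, it follows that $g'z$ and $zg'$
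both equal $gz+O(\dt)$. Therefore
\[
ug'z=(w\oplus1)z+O(\dt),\qquad\beta(k')ug'=uzg'+O(\dt)=(w\oplus1)z+O(\dt).
\]
Let $P$ be the projection onto the coordinates $i\ge1$, and put $e=Pz$. As
$P\beta=P\alpha$, we obtain
\begin{equation}\label{small}
(ug'-1)e=O(\dt),\qquad e(ug'-1)=O(\dt)\qquad\text{in }M_N(\mathfrak N).
\end{equation}

\medskip
\noindent{\it Step 2: lifting to $B$.}
Let $\mathfrak J$ be the kernel of the map $\ell^\infty(B)\to\mathfrak N$. Since
$k_{n+3}k=k$, the support of $\pi_f\phi(k)$ has finite trace. By Kaplansky's
theorem, $\alpha(k)a\alpha(k)$ is a $2$-norm limit of elements
$\alpha(k)b\alpha(k)$ with $b\in M_N(B)$ and $\|b\|\le\|a\|$, for each
$a\in M_N(\N)$. Hence $h_j'$ lifts to a self-adjoint element
$\tilde h_j\in M_N(\ell^\infty(B))$. Replace $\tilde h_j$ by
$(1-b)^{1/2}\tilde h_j(1-b)^{1/2}$, where $b$ is far enough along a quasicentral
approximate unit of $\mathfrak J$. Then also
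\[
[\tilde h_j,\alpha(c)]=O(\dt)\quad\text{in }M_N(\ell^\infty(B)),
\qquad c\in\mathcal F .
\]
Consider the path $s\mapsto u\,e^{is\tilde h_1}e^{is\tilde h_2}$, $s\in[0,1]$.
Each term of this sequence of paths starts at $u$ and has defect $O(\dt)$. Write
its end point as $1+y$, with $y\in M_N(\ell^\infty(B))$. The image of $1+y$ in
$M_N(\mathfrak N)$ is $ug'$.

\medskip
\noindent{\it Step 3: removing the error.}
By \eqref{small}, the element $y-(1-e)y(1-e)$ has norm $O(\dt)$ modulo
$\mathfrak J$. So there is $y'\in M_N(\ell^\infty(B))$ with
\[
y'-y=O(\dt),\qquad y'\equiv(1-e)y(1-e)\pmod{M_N(\mathfrak J)} .
\]
Each term $u_l'=1+y_l'$ of this sequence has defect $O(\dt)$ and lies in
$\U(\mathcal F,\ep)$. Since $k'k_n=k_n$, we have $\alpha(k_n)^{1/2}P(1-e)=0$.
Hence the sequence $(x_0m_1(u_l')x_0)_l$ belongs to $\mathfrak J$. Its image in
$\N$ is bounded and tends to $0$ in measure along $\omega$. Since $f$ is normal
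on $\N$, we get $\lim_\omega f(x_0m_1(u_l')x_0)=0$. This proves the claim.
\end{proof}

\section{Asymptotic unitary equivalence}

\begin{prop}\label{three}
Assume \eqref{c1}, \eqref{c2} and \eqref{c3}, and that every $C_\tau$ satisfies
the UCT. There is a norm-continuous path $v_t\in1+M_3(B)$ with $v_t^*v_t\to1$,
$v_tv_t^*\to1$ and
\[
v_t\,(\phi\oplus\phi\oplus\phi)(c)-(\psi\oplus\phi\oplus\phi)(c)\,v_t\to0
\quad\text{for all }c\in C.
\]
\end{prop}

\begin{proof}
Let $\mathcal F_n$ be increasing finite self-adjoint sets with dense union in the
unit ball of $C$, and put $\ep_n=2^{-n}$. By \ref{local} and \ref{minimax}, the
class $\U(\mathcal F_n,\ep_n/2)$ contains elements $u$ with $\|m_1(u)\|$
arbitrarily small. By \ref{compress} with $K=1$, the class
$\U(\mathcal F_n,\ep_n)$ contains an element $v_n$ of size $2$.

Both $v_n$ and $v_{n+1}$ lie in $\U(\mathcal F_n,\ep_n)$, and both have $m_2=0$.
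By \ref{convex} with $K=2$, they are joined in this class by a path along which
$\|m_2\|$ is arbitrarily small. By \ref{compress} with $K=2$, they are joined by
a path of size $3$ along which $\dfc_{\mathcal F_n}<2\ep_n$. Concatenate these
paths.
\end{proof}

\begin{thm}\label{MT}
Let $C$ be separable and nuclear, and let $B$ be separable, exact and
$\Z$-stable. Let $\phi,\psi:C\to B$ be homomorphisms such that
$\tau\circ\phi=\tau\circ\psi$ for all $\tau\in T(B)$, and such that every
$C_\tau$ satisfies the UCT. Then $\phi\sim\psi$ if and only if
\[
[\phi]=[\psi]\ \text{ in }KK(X;C,B)\quad\text{and}\quad
\overline R_{\phi,\psi}=0.
\]
\end{thm}

\begin{proof}
Necessity is \ref{nec}. For the converse, put
\[
E=C_b([0,\infty),M_2(M(B)))/C_0([0,\infty),M_2(M(B))).
\]
Let $E_0$ be the commutant of $(\phi\oplus\psi)(C)$ in $E$, and let $G$ be the
quotient of $E_0$ by the annihilator of $(\phi\oplus\psi)(C)$. The projections
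$p=1\oplus0$ and $q=0\oplus1$ belong to $G$, and $p+q=1$.

The entries of the path in \ref{three} define a partial isometry in $M_3(G)$ from
$p\oplus p\oplus p$ to $q\oplus p\oplus p$. So $[p]=[q]$ in $K_0(G)$, and $q$
lies in the ideal generated by $p$. The hypotheses are symmetric in $\phi$ and
$\psi$, because a stable homotopy can be reversed. Applying \ref{three} to
$(\psi,\phi)$ shows that $p$ lies in the ideal generated by $q$. Thus $p$ and $q$
are both full in $G$.

Jiang \cite{Ji} proved that full projections with the same $K_0$-class in a
unital $\Z$-stable algebra are Murray--von Neumann equivalent. So $p\otimes1$ and
$q\otimes1$ are equivalent in $G\otimes\Z$. Lift a partial isometry between them
to a contraction in $(q\otimes1)(E_0\otimes\Z)(p\otimes1)$. This contraction is
represented by a path of contractions in $M(B\otimes\Z)$, which shows that
$\phi\otimes1\sim\psi\otimes1$. Composing with the isomorphism $\lambda$ of
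\ref{Dconv} gives $\phi\sim\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Each $C_\tau$ is a quotient of one ideal of $C$ by another. This extension is
semisplit, since $C$ is nuclear. So $C_\tau$ satisfies the UCT \cite{RS}. Now
apply \ref{nec}, \ref{MT} and \ref{Dconv}.
\end{proof}

\section{AH-algebras and other domains}

\begin{cor}\label{AH}
The conclusion of Theorem \ref{Tmain} holds whenever $C$ is a separable inductive
limit of type I algebras. In particular, it holds for all AH-algebras and all
approximately subhomogeneous algebras.
\end{cor}

\begin{proof}
Such an algebra is nuclear. Its ideals are again inductive limits of type I
algebras, so they satisfy the UCT \cite{RS}.
\end{proof}

\begin{rem}
Let $C=C(Y)$ for a compact metric space $Y$. Then $C_\tau=C_0(Y_\tau)$, where
$Y_\tau$ consists of those points in the support of the spectral measure of
$\tau\circ\phi$ which have a neighbourhood of finite measure. The rotation
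numbers are homomorphisms $K^1(Y_\tau)\to\R$.

There are two extreme cases of \ref{MT}. If $B$ is simple and $\phi$ is
injective, equivariance is automatic, and we recover the invariants of
\cite{L2}. If $B$ is $\mathcal O_\infty$-stable, every $C_\tau$ is zero. Then no
UCT is needed, and we recover Theorem \ref{T2} for exact $B$.
\end{rem}

In the next two corollaries, $B$ is separable, exact and $\Z$-stable, and the
hypotheses make no reference to $KK(X)$.

\begin{cor}\label{hom}
Let $C$ be separable and nuclear, with ideals satisfying the UCT. Let
$(\phi_s)_{s\in[0,1]}$ be a point-norm continuous path of homomorphisms $C\to B$
such that the ideal generated by $\phi_s(c)$ is independent of $s$ for each $c$.
Suppose that for every $\tau\in T(B)$ we have $\tau\circ\phi_0=\tau\circ\phi_1$
and
\[
\Delta_\tau(s\mapsto\phi_s(v))=0\quad
\text{for all invertible }v\in1+M_n(\Ped(C_\tau)),\ n\ge1.
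\]
Then $\phi_0\sim\phi_1$. The condition on determinants is automatic if each
$K_1(C_\tau)$ is a torsion group.
\end{cor}

\begin{proof}
The path is a stable homotopy with $\sigma=0$ and with all rotation numbers zero.
Apply \ref{MT}.
\end{proof}

\begin{cor}\label{W}
Let $C$ be any separable nuclear $C^*$-algebra with $C\cong C\otimes\mathcal W$.
Two homomorphisms $\phi,\psi:C\to B$ satisfy $\phi\sim\psi$ if and only if
$\tau\circ\phi=\tau\circ\psi$ for all $\tau\in T(B)$.
\end{cor}

\begin{proof}
The algebra $\mathcal W$ is simple, nuclear and $KK$-equivalent to zero. So every
subquotient of $C$ is $KK$-equivalent to zero. It therefore satisfies the UCT and
has trivial $K_1$. Also the identity of $C\otimes\mathcal W$ is zero in
$KK(X;C,C)$, so $KK(X;C,B)=0$. Apply \ref{MT}.
\end{proof}

An approximate form of \ref{W}, for maps between stabilized nuclear
$\mathcal W$-stable algebras which are bijective on traces, is part of the
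argument of \cite{OA}.

We end with a continuous analogue of \ref{T0}. It shows that \eqref{c3} cannot be
replaced by a condition on $K_1(C)$. For related examples see \cite{RoS}.

\begin{exm}\label{Ex}
Let $p$ be a projection on $\ell^2$ of infinite rank, and let $e_1\le p$ and
$e_2\le1-p$ be projections of rank one. Put $B=\Z\otimes(\K+\C p)$ and
$C=C_0((0,1])$. Let $z\in\Z$ be a positive contraction with Lebesgue
distribution. For $t\in[0,1]$ define $\phi_t(g)=g(a_t)$, where
\[
a_t=1\otimes p-(z-1+t)_+\otimes e_1+(z-t)_+\otimes e_2 .
\]
Let $\tau_0=\tau_\Z\otimes\Tr$. For $g\ge0$, the value $\tau_0(\phi_t(g))$ is
$\int_0^1g$ if $g(1)=0$, and $\infty$ otherwise. Every $\tau\in T(B)$ restricts
to a multiple $r\tau_0$ on the simple ideal $\Z\otimes\K$, with $r\in[0,\infty]$.
If $r>0$, then $\tau(\phi_t(g))=r\tau_0(\phi_t(g))$. If $r=0$, then $\tau$
factors through the quotient $\Z$, where $a_t=1$. Thus $\tau\circ\phi_t$ is
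independent of $t$ for every $\tau$. The path $(\phi_s)_{0\le s\le t}$ is
therefore a stable homotopy, and $\phi_0$ and $\phi_t$ satisfy \eqref{c1} and
\eqref{c2}.

Here $C_{\tau_0}=C_0((0,1))$. Its $K_1$-group is generated by $v=e^{2\pi ig}$,
where $g$ is real, equal to $0$ near $0$ and equal to $1$ near $1$. The elements
$a_s$ commute with each other, and
\[
\tau_0\big(g(a_t)-1\otimes p\big)=\int_{1-t}^1(g-1)+\int_0^{1-t}g=\int_0^1g-t .
\]
So the rotation number of $v$ is $\tau_0(g(a_t)-g(a_0))=-t$. On the other hand,
elements of $\mathcal R$ take integer values at $\tau_0$, because $\tau_0$ maps
$K_0(\Z\otimes\K)$ onto the integers. By \ref{nec}, $\phi_0\not\sim\phi_t$ for
$0<t<1$, although $K_*(C)=0$.
\end{exm}

\begin{rem}
The conditions of Theorem \ref{Tmain} imply approximate unitary equivalence, but
they are not necessary for it. We do not determine here which values of the
invariant occur. Codomains which are not exact or not $\Z$-stable are not
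covered, and these include some of the algebras in Theorem \ref{T1}.
\end{rem}

\end{document}
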